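\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{$S$-integral points on diagonal affine conics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An affine conic can have integral points everywhere locally and none globally. For a finite set of primes $S$ and an $S$-unit $n$ we determine the exact proportion of the locally soluble conics $ax^2-by^2=n$ which have an $S$-integral point, as $a$ and $b$ run over all positive integers. For $ax^2-by^2=1$ over $\Z$ this proportion is an Euler product, equal to about $45\%$.
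\end{abstract}

\section{Introduction}

An equation with an integer solution also has solutions in $\R$ and in every ring $\Z_p$. It satisfies the integral Hasse principle if the converse holds. More generally, let $S$ be a finite set of primes and put $\Z_S=\Z[1/p:p\in S]$. We call an equation locally soluble over $\Z_S$ if it has solutions in $\R$, in $\Q_p$ for $p\in S$ and in $\Z_p$ for $p\notin S$. One can again ask whether this forces a solution in $\Z_S$.

For the representation of a non-zero integer by an indefinite quadratic form the answer depends on the number of variables. With four or more variables there are no failures. With three variables the failures come from the Brauer--Manin obstruction \cite{CTX}, and they make up $0\%$ of the diagonal family \cite{Mit}. With two variables the obstruction lies in the class group of a real quadratic order, and much less is known. The equations $ax^2-by^2=1$ were already studied by Legendre and Dirichlet, who gave criteria when $ab$ has few prime factors; see \cite{Lem}.

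How often, then, does a locally soluble conic have a global point? Fix $S$ and a positive integer $n$ whose prime factors lie in $S$, and consider the family
\[
X_{a,b}:\ ax^2-by^2=n,\qquad a,b\geq 1 .
\]
Negative $n$ are covered by exchanging $a$ and $b$. We compare the quantities
\begin{align*}
N_{\loc}(B)&=|\{a,b\le B: X_{a,b}\text{ is locally soluble over }\Z_S\}|,\\
N(B)&=|\{a,b\le B: X_{a,b}(\Z_S)\neq\emptyset\}|.
\end{align*}

Friedlander and Iwaniec \cite{FI} counted diagonal conics with a rational point. For integral points the closest results are due to Koymans and Pagano, who build on the method of Smith \cite{Smi}. They proved Stevenhagen's conjecture on the negative Pell equation \cite{KP2}. They also showed \cite{KP1} that for a fixed prime $\ell\equiv 3\bmod 4$ the principal form of $\Q(\sqrt d)$ represents $\ell$ for half of the squarefree multiples $d$ of $\ell$ for which it does so rationally. These theorems concern maximal orders and unit groups of rank one. For non-maximal orders and ray class groups there are heuristics of Stevenhagen \cite{Ste} and of Bartel and Pagano \cite{BP}. In our family both coefficients vary, orders of every conductor occur, and the unit rank can be as large as $1+|S|$.

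The answer involves the following local invariants. Let $\Omega_p$ be the set of $(a,b)\in\Z_p^2$ with $ab\ne0$ for which $X_{a,b}$ satisfies the local condition at $p$, and let $\mu_p$ be the Haar measure on $\Z_p^2$. Put $D=ab$ and $K_p=\Q_p[X]/(X^2-D)$, and define
\[
U_p=\begin{cases}\Z_p[\sqrt D]^\times & p\notin S,\\ \{\beta\in K_p^\times:\Nm\beta\in\Z_p^\times\} & p\in S.\end{cases}
\]
Let $T_p$ be the $2$-primary torsion subgroup of $K_p^\times/\Q_p^\times U_p$ and let $T=\bigoplus_pT_p$. Note that $2T_p=0$ unless $p\notin S$ and $p^2\mid D$. Let $u$ be the number of $p\in S$ for which $D$ is a square in $\Q_p$. For a finite abelian group $H$ let $\gamma_u(H)$ be the probability that $y_0\in\langle y_1,\dots,y_u\rangle$, where the $y_i\in H$ are independent and uniform. In particular $\gamma_0(H)=1/|H|$.

\begin{theorem}\label{main}
As $B\to\infty$ we have
\[
N_{\loc}(B)\sim\frac2\pi\prod_p\frac{\mu_p(\Omega_p)}{1-1/p}\cdot\frac{B^2}{\log B},
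\qquad
\frac{N(B)}{N_{\loc}(B)}\longrightarrow\int (1-2^{-1-u})\,\gamma_u(2T)\,d\mu .
\]
Here $\mu$ is the product of the probability measures $\mu_p/\mu_p(\Omega_p)$ on the sets $\Omega_p$. The limit lies strictly between $0$ and $1$.
\end{theorem}

The factor of the product at an odd prime outside $S$ is $1$. Over $\Z$ we deduce the following.

\begin{theorem}\label{overZ}
\begin{enumerate}[label=(\roman*)]
\item For $S=\emptyset$ and $n=1$ we have $N_{\loc}(B)\sim\frac{13}{8\pi}B^2/\log B$ and
\[
\frac{N(B)}{N_{\loc}(B)}\longrightarrow\frac{43}{91}\prod_{p>2}\left(1-\frac{1-2^{2-v_2(p^2-1)}}{2p(p+1)}\right)\approx0.45 .
\]
\item Let $n\geq1$ be arbitrary. Among the conics $X_{a,b}$ with $a,b\le B$ which are locally soluble over $\Z$, the proportion with an integer point has positive lower limit, and upper limit at most $1-2^{-1-\omega(n)}$.
\end{enumerate}
\end{theorem}

We do not obtain the exact proportion in (ii). For general $n$ it depends on the odd part of the class group, about which our method says nothing. We also make no attempt at error terms.

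The moment calculation below follows ideas of Heath-Brown \cite{HB} and of Fouvry and Kl\"uners \cite{FK}. From Smith \cite{Smi} we take the decomposition into boxes, and the idea of playing a grid of small primes against one large prime by means of the Chebotarev theorem. We do not use his governing expansions or reflection principles. We work instead with one $2$-adic relation matrix, obtained from Koch's presentation of a pro-$2$ Galois group \cite{Koch} by Fox calculus, as in Morishita's analogy between primes and links \cite{Mor}. Choosing the presentation at random makes the relevant part of this matrix equidistributed.

\subsubsection*{Structure}
In Section 2 we describe the obstruction and express it in terms of the relation matrix. In Section 3 we count the locally soluble conics, and then study the matrix first modulo $2$ and afterwards $2$-adically. Theorem \ref{overZ} is deduced at the end.

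\section{The class group obstruction}

In this section $a,b\le B$ are fixed, $D=ab$ is not a square and $K=\Q(\sqrt D)$. We assume that $(a,b)\in\Omega_p$ for $p\in S$, and that no prime outside $S$ divides both $a$ and $b$.

\subsection{The obstruction for a single conic}

Let $K_\infty^+$ be the group of totally positive elements of $K\otimes\R$ and put
\[
C=\mathbb A_K^\times\Big/K^\times K_\infty^+\prod_pU_p .
\]
This is a quotient of a narrow ring class group, so it is finite. We write it additively. The id\`eles of $\Q$ are trivial in $C$, and hence there is a natural map $T\to C$.

Define an id\`ele $\alpha$ as follows. For $p\in S$ let $\alpha_p$ be any element of norm $an$. For $p\notin S$ dividing $a$ let $\alpha_p=a+\sqrt D$. All other components are $1$. For $p\notin S$ the element $\alpha_p$ generates the ideal $a\Z_p+\sqrt D\,\Z_p$ of $\Z_p[\sqrt D]$, and $\alpha_p^2\in aU_p$. So $\alpha$ defines an element $q\in T$ with $2q=0$.

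\begin{lemma}\label{obstruction}
We have $X_{a,b}(\Z_S)\ne\emptyset$ if and only if $q$ maps to $0$ in $C$. The conic is locally soluble if and only if $q$ maps into $2C$.
\end{lemma}

\begin{proof}
Via $\beta=ax+y\sqrt D$, the local points at $p$ are the elements of $\alpha_pU_p$ of norm $an$. A global point therefore trivialises $\alpha$. Conversely, suppose that $\alpha$ is trivial in $C$. Then some totally positive $\beta\in K$ lies in every $\alpha_pU_p$. The positive number $\Nm\beta/an$ is a unit at every prime, so it equals $1$.

Suppose that there are local points $\beta_p$. By Hasse--Minkowski some $\beta\in K$ has norm $an$, and we may take $\beta_p=\beta$ for almost all $p$. By Hilbert 90 there is an id\`ele $\gamma$ with $\beta_p/\beta=\gamma_p/\bar\gamma_p$. So $\alpha$ has the same class as $\gamma/\bar\gamma$, which is that of $\gamma^2$. Conversely, if $\alpha$ has the class of $\gamma/\bar\gamma$, the first argument gives $\beta$ of norm $an$ with $\beta\gamma_p/\bar\gamma_p\in\alpha_pU_p$ for all $p$.
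\end{proof}

\subsection{A relation matrix for the class group}

Write $a=a_0a'$ and $b=b_0b'$, where $a_0b_0$ is the part of $D$ composed of $2$, the primes in $S$ and the primes whose square divides $D$. Put $m=8a_0b_0\prod_{p\in S}p$. The primes dividing $m$ are called \emph{bad}. The prime factors $p_1,\dots,p_r$ of the squarefree number $a'b'$ are called \emph{good}, and we assume that $r\geq1$. The \emph{type} of $(a,b)$ consists of $a_0$, $b_0$ and the classes of $a',b'$ modulo $m$. It determines $u$, and for bad $p$ it determines $T_p$, the component $q_p$ and whether $(a,b)\in\Omega_p$.

Let $B$ exceed the primes of $S$. Let $G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified at all primes greater than $B$, and let $G_p$ be the Galois group of the maximal pro-$2$ extension of $\Q_p$. For odd $p\le B$ choose a generator $\tau_p$ of the inertia subgroup of $G_p$. At $2$ choose two inertia elements dual to the characters $\chi_{-4},\chi_8$. The images of all these elements generate $G$ minimally, and they are dual to the characters $\chi_{p^*},\chi_{-4},\chi_8$, where $p^*=\pm p\equiv1\bmod 4$. Let $F$ be the free pro-$2$ group on them and write $G=F/R$.

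Choose a Frobenius element $\sigma_p\in G_p$, with $\chi_{p^*}(\sigma_p)=1$ if $p$ is odd. Let $y_p\in F$ be \emph{any} lift of its image in $G$. The group $G_p$ is minimally generated by $\sigma_p$ and the chosen inertia elements at $p$. Write $G_p=F_p/R_p$ accordingly, and map $F_p$ to $F$ by sending $\sigma_p$ to $y_p$.

The images of the $R_p$ generate $R$ as a closed normal subgroup. Indeed, by \cite[Chapter 6]{Koch} this is equivalent to the injectivity of
\[
H^2(G,\F_2)\to\bigoplus_{p\le B}H^2(G_p,\F_2).
\]
The left side embeds in the Brauer group of $\Z[1/p:p\le B]$. By reciprocity, a Brauer class which vanishes at all finite places is zero.

Let $\I=\Q_2/\Z_2$, with $F$ acting through the character $\chi_D$ of $K$. A cocycle $z:F\to\I$ can take arbitrary values on the generators, and $z(y)=\sum_\tau\partial_\tau(y)z(\tau)$. Let $\nu_y(\mathbf w)$ be the coefficient of the word $\mathbf w$ in the Magnus expansion $\tau\mapsto1+X_\tau$ of $y$. Then
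\begin{equation}\label{fox}
\partial_\tau(y)=\sum_{\mathbf w}\nu_y(\mathbf w\tau)(-2)^{|\mathbf w|},
\end{equation}
where $\mathbf w$ runs over the words in those generators on which $\chi_D=-1$.

The module $\I$ is the kernel of the trace from $\operatorname{Ind}_K^{\Q}(\Q_2/\Z_2)$ to $\Q_2/\Z_2$, and this trace is surjective on invariants. So $H^1(G,\I)$ is the kernel of corestriction. By class field theory it consists of the id\`ele class characters of $K$ of $2$-power order which are trivial on $\mathbb A_\Q^\times$ and unramified above all $p>B$. In the same way $H^1(G_p,\I)=\operatorname{Hom}(K_p^\times/\Q_p^\times,\Q_2/\Z_2)$.

Let $W_p$ be the group of cocycles on $F_p$ which factor through $G_p$ and whose character is trivial on $U_p$. Its Pontryagin dual is $T_p$ if $p\in S$ splits in $K$. In all other cases it is $\Z_2\oplus T_p$. The factor $\Z_2$ comes from the coboundaries if $K_p$ is a field, and from the unramified characters if it is not. By the theory of elementary divisors, $W_p$ is therefore defined by equations $d_ih_i(z)=0$. Here the linear forms $h_i$ are part of a $\Z_2$-basis, the $d_i$ are powers of $2$, and $T_p=\bigoplus_i\Z/d_i\Z$. There are three cases.
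\begin{itemize}
\item If $p\nmid mD$, the only equation is $z(\tau_p)=0$.
\item If $p$ is good, choose $s\in\{0,1\}$ with $\chi_D(\sigma_p\tau_p^s)=1$. The tame relation gives the single equation $2z(\sigma_p\tau_p^s)=0$.
\item The bad primes give $t+u$ equations in total, where $t=\omega(m)+1$. We choose these once and for all for each type.
\end{itemize}

Pull the forms $h_i$ of the good and bad primes back to cocycles on $F$ which vanish on $\tau_p$ for $p\nmid mD$. They become the rows $A_i$ of a matrix $A$ over $\Z_2$. It has $r$ good and $t+u$ bad rows, and $r$ good and $t$ bad columns. A row vector $\lambda\in\Z_2^{r+t+u}$ has an image in $T=\bigoplus_i\Z/d_i\Z$.

\begin{lemma}\label{matrix}
We have $X_{a,b}(\Z_S)\neq\emptyset$ if and only if $\lambda A=0$ for some $\lambda$ with image $q$. The conic is locally soluble if and only if $\lambda A\equiv0\bmod 2$ for some such $\lambda$.
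\end{lemma}

\begin{proof}
The cocycles with $d_iA_i(z)=0$ for all $i$ factor through $G$, and their classes are exactly the characters of $C\otimes\Z_2$. The coboundaries form a divisible group. So $C\otimes\Z_2$ is a direct summand of $\Z_2^{r+t}/\langle d_iA_i\rangle$, and the map from $T$ is induced by $\lambda\mapsto\lambda A$. Now apply Lemma \ref{obstruction}.
\end{proof}

We identify column vectors modulo $2$ with quadratic characters. Since coboundaries satisfy all local conditions, the columns of $A$ at the generators with $\chi_D=-1$ sum to zero. In particular $A\chi_D\equiv0\bmod 2$.

Modulo $2$, an entry of $A$ is the value of the character of its column on the local element of its row, written additively. For distinct good indices $A_{il}\equiv\varepsilon_{il}$, where $(-1)^{\varepsilon_{il}}=(\frac{p_i}{p_l})$. The diagonal entries are then determined by $A\chi_D\equiv0$. Quadratic reciprocity says that
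\begin{equation}\label{qr}
\varepsilon_{il}+\varepsilon_{li}=\theta_i\theta_l,\qquad\theta_i=\tfrac{p_i-1}{2}\bmod 2 .
\end{equation}
All entries in bad rows or bad columns are determined modulo $2$ by the type and the classes of the $p_i$ modulo $m$.

\section{The proof of Theorem \ref{main}}

Put $L=\log\log B$. We fix a constant $0<\eta\le1/100$, which will later be taken small.

\subsection{The local count}

We will use the following estimate \cite[Lemma 2]{FI}. If $\alpha_x,\beta_y$ are supported on odd integers and have absolute value at most $1$, then
\begin{equation}\label{bilinear}
\sum_{x\le X,\ y\le Y}\alpha_x\beta_y\Big(\frac xy\Big)\ll(X^{5/6}Y+XY^{5/6})(\log 3XY)^{7/6}.
\end{equation}

For given $a_0,b_0$ we divide the primes not dividing $m$ into \emph{cells}. A prime $p\le\exp(L^4)$ is called \emph{tiny} and forms a cell by itself. The remaining range is cut into intervals $(y,y+y(\log B)^{-2}]$, and a cell consists of the primes of one interval in one class modulo $m$. A \emph{box} is a product $\XX=X_1\times\dots\times X_r$ of distinct cells, each assigned to $a'$ or to $b'$. We view it as a set of pairs $(a,b)$, all of the same type. An index $i$ is \emph{large} if $\log\log p\geq10\eta L$ on $X_i$, and \emph{medium} if $\eta L\le\log\log p\le2\eta L$ on $X_i$. Let $\Lambda$ be the set of large indices.

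Call a primitive real character \emph{exceptional} if its conductor is at most $\exp((\log B)^{4\eta})$ and its $L$-function has a real zero greater than $1-(\log B)^{-5\eta}$. By the theorems of Landau--Page and Siegel \cite{Dav} there is at most one, and its conductor $q_0$ exceeds $(\log B)^{100}$ when $B$ is large.

We discard the following pairs. In each case a trivial count shows that there are $o(B^2/\log B)$ of them.
\begin{enumerate}[label=(\arabic*)]
\item Pairs with $a_0b_0>(\log B)^4$. Here we use that $\sum(a_0b_0)^{-2/3}$ converges.
\item Pairs with $r>10L$, and pairs for which $a'$ or $b'$ has no large index.
\item Pairs with two good primes in one interval. There are $O(B^2L(\log B)^{-2})$ of these.
\item Pairs with a non-tiny good prime in a cell of fewer than $y(\log B)^{-20}$ elements. Note that there are only $O((\log B)^7)$ non-tiny cells.
\item Pairs whose box is not contained in $[1,B]^2$.
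\item If $q_0$ has a non-tiny prime factor, we delete one such prime from its cell and discard the pairs with $ab$ divisible by it. Otherwise we discard the pairs for which the odd part of $q_0$ divides $mD$.
\end{enumerate}
What remains is a disjoint union of boxes. By (6), no character whose conductor is composed of bad primes and primes from the cells of one box is exceptional.

\begin{lemma}\label{legendre}
Let $\mathcal E$ be a set of pairs $i<l$, at least one of which meets $\Lambda$. Then
\[
\sum_{\XX}\ \prod_{(i,l)\in\mathcal E}\Big(\frac{p_i}{p_l}\Big)\ll\exp(-L^3)\,|\XX| .
\]
\end{lemma}

\begin{proof}
Let $c\in\Lambda$ occur in $\mathcal E$. If $c$ is paired with a non-tiny index, fix the other primes and apply \eqref{bilinear} to these two, using (4). Otherwise the sum over $p_c$ is, up to sign, $\sum_{p\in X_c}(\frac pd)$, where $1<d\le\exp(10L^5)$ is squarefree and prime to $m$. Detect the class modulo $m$ by characters. All the characters that result are non-principal and not exceptional. The prime number theorem for characters \cite[Chapter 20]{Dav} then saves a factor $\exp(-(\log B)^{4\eta})$.
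\end{proof}

For a system of symbols $\varepsilon=(\varepsilon_{il})$ let $\XX(\varepsilon)$ be the corresponding subset of $\XX$. There are $\exp(O(L^2))$ such systems. Lemma \ref{legendre} shows that, up to an error $O(\exp(-L^3)|\XX|)$ in each $|\XX(\varepsilon)|$, the symbols $\varepsilon_{il}$ with $i<l$ which meet $\Lambda$ are uniform, independent, and independent of the other symbols.

Call a type \emph{soluble} if $(a,b)\in\Omega_p$ for all bad $p$. The local condition at a good prime is $(an,-bn)_{p_i}=1$. Expand the indicator function of these $r$ conditions as a sum over subsets of $\{1,\dots,r\}$. For a soluble type the empty set and the full set each contribute $2^{-r}$, by Hilbert reciprocity. Lemma \ref{legendre} applies to every other subset, because both $a'$ and $b'$ have a large index. So a box of soluble type contains $(1+o(1))2^{1-r}|\XX|$ locally soluble pairs.

By the Selberg--Delange method \cite[Lemma 1]{FI}, the sum of $2^{1-r}$ over the pairs of one fixed type is asymptotic to
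\[
\frac2\pi\cdot\frac{1}{a_0b_0\varphi(m)^2}\prod_{p\mid m}\Big(1-\frac1p\Big)\prod_{p\nmid m}\Big(1-\frac1{p^2}\Big)\cdot\frac{B^2}{\log B}.
\]
For a soluble type, the factor at $p$ is $(1-1/p)^{-1}$ times the measure of the part of $\Omega_p$ compatible with the type. The sum over all pairs with given $a_0,b_0$ satisfying (1) is $O(B^2/(a_0b_0\log B))$ uniformly. We may therefore sum over the types by dominated convergence. This proves the first formula of Theorem \ref{main}, and it shows that each type occurs with its $\mu$-measure.

From now on we fix a soluble type, on which implied constants may depend, and we put $k=u+1$. It remains to show that within this type
\begin{equation}\label{goal}
\frac{|\{a,b\le B:X_{a,b}(\Z_S)\ne\emptyset\}|}{|\{a,b\le B:X_{a,b}\text{ locally soluble}\}|}\longrightarrow(1-2^{-k})\,\gamma_u(2T).
\end{equation}

Let $\mathcal Q$ be a set of primes and let $\omega_{\mathcal Q}$ count prime factors in $\mathcal Q$. For $0<z\le2$ we have \cite[Chapter III.3]{Ten}
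\[
\sum_{x\le X}2^{-\omega(x)}z^{\omega_{\mathcal Q}(x)}\ll\frac X{\sqrt{\log X}}\exp\Big(\frac{z-1}2\sum_{p\in\mathcal Q,\ p\le X}\frac1p\Big).
\]
Taking $z$ close to $1$, we see that we may restrict to \emph{regular} boxes. By this we mean the following.
\begin{itemize}
\item We have $r\sim L$, and $f:=r-|\Lambda|$ is at most $11\eta r$.
\item Each of $a',b'$ has $(\frac12+o(1))\eta L$ medium indices.
\item Each of $a',b'$ has $\gg L$ large indices in every reduced class modulo $m$.
\end{itemize}
Let $\Lambda_0$ be the set of large indices with $p_i\equiv-1\bmod m$.

\subsection{The matrix modulo 2}

In this subsection we fix a regular box and work over $\F_2$. Let $V$ be the left kernel of $A$. Let $V^*\supseteq V$ be the space of row vectors which kill the bad columns; it depends only on the box. We write $\mathbf e_i$ for the standard basis vectors and $\mathbf 1$ for the constant vector in $\F_2^r$.

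\begin{lemma}\label{facts}
\begin{enumerate}[label=(\roman*)]
\item The bad rows are linearly independent. The space $V^*$ has dimension $r+u$, and its elements can have any bad part.
\item No non-zero element of $V$ has constant good part.
\item If a row vector $v$ and a column vector $w$ have the same good part, then for $i,l\in\Lambda_0$ we have
\[
vA(\mathbf e_i+\mathbf e_l)+(\mathbf e_i+\mathbf e_l)Aw=v_i+v_l .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The bad rows are independent elements of $\bigoplus_{\ell\mid m}\Q_\ell^\times/\Q_\ell^{\times2}$, and the columns are characters of this group. The bad columns restrict to a basis of the characters of the units. The column of $p_i$ is unramified, with value $(\frac\ell{p_i})$ at $\ell$. Every reduced class modulo $m$ occurs among the $p_i$. So the columns span all characters, and the good rows span all vectors on the $t$ bad columns. This gives (i).

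We also see that the bad rows vanish in the columns $l\in\Lambda_0$. Since $\chi_D$ is even, the diagonal entry of such a column is $\sum_{i\ne l}\varepsilon_{li}+\sum_i\theta_i$. By \eqref{qr} the column sums to $\theta_l=1$. Together with (i) this gives (ii).

In (iii) the bad parts contribute nothing, since $p_i\equiv p_l\equiv-1\bmod m$. By \eqref{qr} the good parts contribute $\sum_{h\ne i}\theta_hv_h+\sum_{h\neq l}\theta_hv_h=v_i+v_l$.
\end{proof}

An unramified quadratic character lies in $W_p$, so the rows with $d_i=1$ vanish in the good columns. By (i) they are therefore independent on the bad columns. Hence at most one $v_0\in V^*$ has the same image as $q$ in $T/2T$. There is one, because the box contains locally soluble pairs. By Lemma \ref{matrix}, a pair in the box is locally soluble if and only if $v_0\in V$. The good part of $v_0$ is the indicator function of the primes of $a'$.

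We now fix the symbols which do not meet $\Lambda$ and choose the others uniformly at random. We call vectors \emph{free} if their good parts together with $\mathbf 1$ are linearly independent. We call them \emph{free on $\Lambda$} if this remains true after restriction to $\Lambda$.

\begin{lemma}\label{rank}
Let each of $\xi_1,\dots,\xi_j$ be a row or a column vector. Let $\Phi\in(\F_2^r)^j$ be the list of the good parts of the products $\xi_sA$ or $A\xi_s$.

If the $\xi_s$ are free, then each value of $\Phi$ has probability $O_j(2^{-jr+jf})$. If they are free on $\Lambda$, then it has probability $O_j(2^{-jr})$. In that case the linear forms $\zeta\in(\F_2^r)^j$ which are constant on the range of $\Phi$ are those with
\[
\zeta_s=\sum_{s'}m_{ss'}\xi_{s'}+c_s\mathbf 1\quad\text{on the good indices},\qquad(m_{ss'})\text{ alternating}.
\]
\end{lemma}

\begin{proof}
Changing the symbol of the pair $\{i,l\}$ adds $(\mathbf e_i+\mathbf e_l)\otimes(\mathbf e_i+\mathbf e_l)$ to $A$. So $\Phi$ is uniform on an affine subspace. Write $\xi(i),\zeta(i)\in\F_2^j$ for the vectors of $i$-th coordinates. Then $\zeta$ is constant on this subspace if and only if
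\[
\langle\xi(i)+\xi(l),\zeta(i)+\zeta(l)\rangle=0
\]
for all pairs meeting $\Lambda$. Choose $h_0,\dots,h_j$ such that the $\xi(h_s)$ form an affine basis. For $l\in\Lambda$ the vectors $\xi(l)+\xi(h_s)$ span $\F_2^j$, so $\zeta(l)$ is determined by the $\zeta(h_s)$. This leaves $O_j(2^{jf})$ possibilities for $\zeta$.

In the second case take the $h_s$ in $\Lambda$, so that every $\zeta(l)$ is determined. The conditions among the $h_s$ say that the affine map $\xi(h_s)\mapsto\zeta(h_s)$ has alternating linear part. Conversely every such map gives a solution.
\end{proof}

The event $v_0\in V$ has probability $2^{1-r}$. In the next two lemmas we condition on it.

\begin{lemma}\label{moments}
Suppose that $11(j+2)\eta<1$. The expected number of tuples $(v_1,\dots,v_j)\in V^j$ with prescribed bad parts, such that $v_0,\dots,v_j$ are linearly independent, is $2^{jk-j(t+u)}+o(1)$.
\end{lemma}

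\begin{proof}
By Lemma \ref{facts}(ii) only free tuples $(v_0,\dots,v_j)$ contribute. Those which are not free on $\Lambda$ form a proportion $O(2^{f-r})$ of all tuples. By Lemma \ref{rank} they contribute $O(2^{(j+2)f-r})=o(1)$.

For a row vector $v$ let $\hat v$ be the column vector with the same good part and with bad part $0$. The alternating form $[v,v']=vA\hat v'+v'A\hat v$ does not depend on the symbols. For $v\in V^*$ we have $vA\mathbf 1=vA\chi_D=0$. Let $v_0,\dots,v_j\in V^*$ be free on $\Lambda$. By Lemma \ref{rank}, the conditional probability that they all lie in $V$ is $2^{-j(r-1)+\binom{j+1}2}$ if they are pairwise orthogonal, and $0$ otherwise.

We count orthogonal tuples by choosing $v_1,v_2,\dots$ in turn. For all but a proportion $o(1)$ of the choices, $v_0,\dots,v_{s-1}$ and $\mathbf 1$ are independent on $\Lambda_0$. By Lemma \ref{facts}(iii) the $s$ orthogonality conditions on $v_s$ are then independent already on the span of the $\mathbf e_i+\mathbf e_l$ with $i,l\in\Lambda_0$. This span lies in $V^*$ and has bad part $0$. So the number of tuples is $(1+o(1))2^{j(r+u)-j(t+u)-\binom{j+1}2}$, and the lemma follows.
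\end{proof}

In particular $|V|$ has bounded expectation. So $\dim V\le d_0$ outside an event whose probability tends to $0$ as $d_0\to\infty$. Fix a large index $i_0$.

\begin{lemma}\label{generic}
Fix $d_0$ and $\vartheta>0$. With probability $1-o(1)$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item No non-zero $v\in V$ is constant on $\Lambda$.
\item Let $v\in V$, and let $w$ be a column vector with $w_{i_0}=0$ such that $Aw$ has at most $d_0$ non-zero good entries. If $(v,w)\ne0$, then the average of $(-1)^{v_i+w_i}$ over the medium indices has absolute value at most $\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $O(2^f)$ vectors which are constant on $\Lambda$. By Lemmas \ref{facts}(ii) and \ref{rank}, each non-zero one lies in $V$ with probability $O(2^{2f-r})$. This proves (i). Granted (i), we need only consider vectors $v\notin\langle v_0\rangle$ for which $v_0,v$ are free on $\Lambda$. Each lies in $V$ with probability $O(2^{-r})$. So with probability $1-o(1)$ the set $V\setminus\langle v_0\rangle$ avoids any given set of exponentially small density.

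By Hoeffding's inequality, the vectors or pairs violating the bound in (ii) have exponentially small density. The vector $v_0$ satisfies that bound by regularity. This settles the case $w=0$.

Suppose next that $w\ne0$ and that its good part equals that of some $v'\in V$ up to a constant. Apply Lemma \ref{facts}(iii) to $v'$ and to $w$ or $w+\chi_D$. It shows that $v'$ is constant on $\Lambda_0$ apart from at most $d_0$ indices. This is false for $v_0$, and such vectors have exponentially small density. So we may assume that $v'=0$. Then $w$ is a non-trivial character modulo $m$, and $Aw$ has $\gg L$ non-zero good entries. This is a contradiction.

In the remaining case a basis of $\langle v_0,v\rangle$ together with $w$ is free. There are $O(r^{d_0})$ possibilities for the good part of $Aw$. By Lemma \ref{rank}, the pairs which are not free on $\Lambda$ contribute $O(r^{d_0}2^{4f-r})$ to the expected number of violations. The others contribute $O(r^{d_0})$ times an exponentially small density.
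\end{proof}

\subsection{The 2-adic matrix}

Delete the column $i_0$ from $A$. This changes neither its left kernel nor that of its reduction. Fix $\varepsilon$ with $v_0\in V$, and write $\dim V=\rho+k$, so that $\rho\geq0$.

Choose a set $P$ of good rows which together with the bad rows forms a basis of the row space modulo $2$. Add $\rho$ standard basis vectors to obtain an invertible square matrix $Q$. Let $A_1$ consist of the other $\rho+k$ good rows and write
\[
A_1Q^{-1}=(H_P,H_m,H_0),\qquad H=(H_m,H_0),
\]
according to the three kinds of rows of $Q$. These choices depend only on $\varepsilon$ and the box. The reduction of $H$ is constant on $\XX(\varepsilon)$, and $H_0\equiv0\bmod2$.

The left kernel of $A$ consists of the vectors $(-\lambda H_P,-\lambda H_m,\lambda)$ with $\lambda H_0=0$. Projection to the last block identifies $V$ with $\F_2^{\rho+k}$. By Lemma \ref{matrix}, $X_{a,b}(\Z_S)\neq\emptyset$ if and only if there is a $\lambda$ with
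\begin{equation}\label{event}
\lambda\equiv v_0\bmod 2,\qquad\lambda H_0=0,\qquad-\lambda H_m\mapsto q_m\in T_m .
\end{equation}
Here $T_m=\bigoplus_{p\mid m}T_p$ and $q_m$ is the corresponding component of $q$.

We now choose the lifts $y_p$ independently and Haar-uniformly in their cosets of $R$. This affects $H$, but not the solubility of the conic. Call $\varepsilon$ \emph{generic} if $v_0\in V$, $\dim V\le d_0$, and the conclusions of Lemma \ref{generic} hold with $\vartheta=2^{-2d_0-t-1}$.

\begin{lemma}\label{digits}
Fix $e\geq1$ and an integer matrix $\Theta\not\equiv0\bmod 2$ of the same shape as $H$. Put $\Psi=\exp\big(2\pi i\operatorname{tr}(\Theta^{\mathsf T}H)/2^{e+1}\big)$. Uniformly for regular boxes and generic $\varepsilon$ we have
\[
\sum_{\XX(\varepsilon)}\mathbb E\,\Psi=o(|\XX(\varepsilon)|)+O(\exp(-L^3)|\XX|).
\]
\end{lemma}

We first deduce \eqref{goal} from this lemma. The second error term is negligible even after summing over $\varepsilon$. By Weyl's criterion $H$ is therefore equidistributed among the lifts of its reduction. The condition \eqref{event} is locally constant on the open set of full measure where $H_0$ has rank $\rho$. So we may compute its probability $\pi(\varepsilon)$ for the Haar measure.

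The left kernel of $H_0$ is then a uniformly distributed direct summand of rank $k$, independent of $H_m$. Put $Y=|V|$. The reduction of this kernel contains $v_0$ with probability $(2^k-1)/(Y-1)$. If it does, choose a random basis $\lambda_0,\dots,\lambda_u$ whose reduction $v_0,v_1,\dots,v_u$ begins with $v_0$. The images $t_s\in T_m$ of the vectors $-\lambda_sH_m$ are independent. Each is uniform in the coset of $2T_m=2T$ given by the bad part of $v_s$.

The element $y_0=t_0-q_m$ is uniform in $2T$, and $2y_0=2t_0$. So \eqref{event} says that $y_0\in\langle2y_0,2t_1,\dots,2t_u\rangle$, which is equivalent to $y_0\in\langle2t_1,\dots,2t_u\rangle$. Let $g(v_1,\dots,v_u)$ be the probability of this. It depends only on the bad parts of the $v_s$, and its average over these is $\gamma_u(2T)$. We obtain
\[
\pi(\varepsilon)=\frac{(2^k-1)\,\Sigma}{\prod_{s=0}^u(Y-2^s)},\qquad\Sigma=\sum g(v_1,\dots,v_u),
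\]
where the sum is over the tuples in $V^u$ with $v_0,\dots,v_u$ independent. Lemma \ref{moments} gives
\begin{equation}\label{mixed}
\mathbb E\Big[\Sigma\prod_{s=u+1}^{j}(Y-2^s)\Big]=\gamma_u(2T)\,2^{jk}+o(1),\qquad
\mathbb E\prod_{s=1}^{j}(Y-2^s)=2^{jk}+o(1),
\end{equation}
for $j\geq u$ and $j\geq0$ respectively, as long as $11(j+2)\eta<1$.

We pass from moments to $\pi(\varepsilon)$ by Newton's identity
\[
\frac1{Y-c}=\sum_{j<J}(-1)^j\frac{\prod_{s\le j}(Y-x_s)}{\prod_{s\le j+1}(x_s-c)}+\frac{(-1)^J}{Y-c}\prod_{s\le J}\frac{Y-x_s}{x_s-c}.
\]
Expand $\prod_{s=0}^u(Y-2^s)^{-1}$ in partial fractions and apply the identity with $x_s=2^{u+s}$. By \eqref{mixed} the remainders contribute $O(2^{Jk-J(J-1)/2})$ to the expectation. The same computation applies with $g$ replaced by $1$. Up to this error and $o(1)$, it follows that
\[
\mathbb E\,\pi(\varepsilon)=\gamma_u(2T)\,(2^k-1)\,\mathbb E\frac1{Y-1}.
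\]
Now apply the identity with $c=1$ and $x_s=2^s$. Up to the same errors,
\[
\mathbb E\frac1{Y-1}=\sum_{j\geq0}\frac{(-2^k)^j}{\prod_{s=1}^{j+1}(2^s-1)}=2^{-k}.
\]
The last equality is the case $z=2^k$ of Euler's formula
\[
\sum_{j\geq0}\frac{(-z)^j}{\prod_{s=1}^j(2^s-1)}=\prod_{s\geq1}(1-2^{-s}z).
\]
Choose $J$ and $d_0$ large, then $\eta$ small, and let $B\to\infty$. This gives \eqref{goal}, and hence Theorem \ref{main}.

It remains to prove Lemma \ref{digits}.

\begin{proof}
\emph{Step 1: choice of indices.} Let $E$ be the constant matrix with $H=A_1Q^{-1}E$. Then $-H$ is the Schur complement of $Q$ in
\[
M=\begin{pmatrix}Q&E\\A_1&0\end{pmatrix}.
\]
Let $\mathbf l_i$ be the columns of $(-A_1Q^{-1},\ I)$ and let $\mathbf r_l$ be the rows of $\binom{-Q^{-1}E}{I}$, both modulo $2$. Expanding to first order, we find that
\begin{equation}\label{perturb}
\text{adding }2^e\Delta\text{ to }M\text{ multiplies }\Psi\text{ by }(-1)^{\sum_{i,l}\Delta_{il}\,\mathbf l_i^{\mathsf T}\Theta\,\mathbf r_l}.
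\end{equation}

For a good index $i$, the vector $\mathbf l_i$ lists the $i$-th coordinates of a basis of $V$. Likewise $\mathbf r_i$ lists those of a basis of the column vectors killed modulo $2$ by the rows in $P$. By genericity the $\mathbf l_i$ with $i\in\Lambda$ span. Also, by Fourier inversion, $(\mathbf l_i,\mathbf r_i)$ takes every value at $\gg L$ medium indices. So we can choose $c\in\Lambda$, a set $U$ of $e+1$ medium indices and $j\in U$ such that
\begin{equation}\label{indices}
\mathbf l_i=0\ \ (i\in U),\qquad\mathbf r_i=0\ \ (i\in U\setminus\{j\}),\qquad\mathbf l_c^{\mathsf T}\Theta\,\mathbf r_j=1 .
\end{equation}

\emph{Step 2: grids.} Write an element of $\XX$ as $(x',x,p)$, where $x\in\prod_{i\in U}X_i$ and $p\in X_c$. Fix $x'$ and the lifts of all primes outside $X_c$. We define $A$ for all $(x,p)$ by \eqref{fox}, using in the good rows the exponents $s$ prescribed by $\varepsilon$. Let $A'(x)$ be obtained by removing the row and the column $c$, and omitting from \eqref{fox} all words which contain $\tau_p$. It does not depend on $p$.

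Let $h$ be a large constant. A \emph{grid} is a set $Z=\prod_{i\in U}Z_i$ with $Z_i\subseteq X_i$ and $|Z_i|=h$. Consider the $x$ for which $(x',x)$ has the symbols prescribed by $\varepsilon$, and colour them by $A'(x)\bmod2^{e+1}$. There are $\exp(O(L^2))$ colours. By a theorem of Erd\H os \cite{Erd}, a subset of $\prod_{i\in U}X_i$ of density $\delta$ contains a grid once all $|X_i|\geq(2/\delta)^{O_{e,h}(1)}$. Our cells have at least $\exp(\frac12(\log B)^\eta)$ elements. So, apart from a remainder of density at most $\exp(-L^3)$, we can partition these $x$ into monochromatic grids. Fix such a grid $Z$.

\emph{Step 3: the top digit.} We work modulo $2^{e+1}$. Call a function on $Z$ \emph{degenerate} if it is a sum of functions each of which ignores some coordinate. There are $\exp(O(h^e))$ degenerate functions. For a set of indices $W$ let $\mathcal P_W$ be the set of functions
\[
\sum_{U'\subseteq U}2^{|U'\setminus W|}f_{U'},
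\]
where $f_{U'}$ depends only on the coordinates in $U'$. Then $\mathcal P_W\mathcal P_{W'}\subseteq\mathcal P_{W\cup W'}$. Since $|U|=e+1$, every element of $\mathcal P_\emptyset+2\mathcal P_{\{l\}}$ is degenerate. Every element of $\mathcal P_{\{i\}}+2\mathcal P_{\{i,l\}}$ is degenerate up to a multiple of $2^e$.

Fix $p$. In \eqref{fox} each letter of $\mathbf w$ carries a factor $2$, so $M_{il}\in\mathcal P_{\{i,l\}}$. If $i,l\ne c$, then $M_{il}$ is a constant plus an element of $2\mathcal P_{\{i,l\}}$. This is because $A'$ is constant on $Z$ and the remaining words contain $\tau_p$. Finally $M_{cj}$ is a degenerate function plus $2^e\mathcal G_{y_p}$, where
\[
\mathcal G_y(x)=\sum_{(i_1,\dots,i_e)}\nu_y(\tau_{x_{i_1}}\cdots\tau_{x_{i_e}}\tau_{x_j})\bmod 2
\]
and the sum is over the orderings of $U\setminus\{j\}$.

Choose an invertible submatrix $Q_0$ of $Q$ which avoids the rows and columns in $U\cup\{c\}$ and misses at most $2e+4$ rows of $Q$. The entries of $Q_0^{-1}$ are constants plus elements of $2\mathcal P_\emptyset$. The Schur complement $M'$ of $Q_0$ in $M$ has bounded size, and on $\XX(\varepsilon)$ the value of $\Psi$ is a fixed function of $M'$. The rules above give
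\[
M'_{il}\in\begin{cases}\mathcal P_\emptyset+2\mathcal P_{\{l\}}&i\notin U\cup\{c\},\\ M_{cl}+\mathcal P_\emptyset+2\mathcal P_{\{l\}}&i=c,\\ \mathcal P_{\{i\}}+2\mathcal P_{\{i,l\}}&i\in U.\end{cases}
\]
So $M'=M''+2^e\Delta$, where $M''$ has degenerate entries. The matrix $\Delta$ is supported on the rows in $U$ and the positions $(c,l)$ with $l\in U$, and $\Delta_{cj}=\mathcal G_{y_p}$.

Adding $2^e\Delta$ to $M'$ is the same as adding it to $M$. By \eqref{perturb} and \eqref{indices} only $\Delta_{cj}$ affects $\Psi$. Moreover, the $x\in Z$ with $(x',x,p)\in\XX(\varepsilon)$ form a product set, and there are at most $2^{(e+1)h}$ product sets in $Z$. We conclude that
\begin{equation}\label{family}
\sum_{x\in Z,\ (x',x,p)\in\XX(\varepsilon)}\Psi=\sum_{x\in Z}(-1)^{\mathcal G_{y_p}(x)}\phi(x),
\end{equation}
where $\phi$ belongs to a family $\mathcal F$ of $\exp(O(h^e))$ functions bounded by $1$. The family $\mathcal F$ depends neither on $p$, nor on $x'$, nor on the lifts.

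\emph{Step 4: most words give cancellation.} Map $F$ to the non-commutative power series over $\F_2$ in the variables $X_\ell$, $\ell\in\bigcup_iZ_i$, modulo terms of degree greater than $e+1$. Here $\tau_\ell\mapsto1+X_\ell$ and the other generators go to $1$. Let $\Gamma$ be the image. It is a finite group of bounded order, and $\mathcal G_y$ depends only on the image of $y$ in $\Gamma$.

The elements congruent to $1$ modulo terms of degree $e+1$ form a central subgroup $\Gamma_0$ of index $\exp(O(h^e))$. For $y'\in\Gamma_0$ we have $\mathcal G_{yy'}=\mathcal G_y+\mathcal G_{y'}$. For $x\in Z$ consider the commutator
\[
y'=[\tau_{x_{i_1}},[\tau_{x_{i_2}},\dots,[\tau_{x_{i_e}},\tau_{x_j}]\dots]]\in\Gamma_0 .
\]
Its leading term has exactly one word ending in $X_{x_j}$, so $\mathcal G_{y'}$ is the indicator function of $x$. It follows that $\mathcal G_y$ is uniform on $\F_2^Z$ when $y$ is uniform on $\Gamma$.

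Fix $\kappa>0$. Call $y\in\Gamma$ \emph{biased} if, for some conjugate of $y$ and some $\phi\in\mathcal F$, the right side of \eqref{family} exceeds $\kappa|Z|$ in absolute value. By Hoeffding's inequality the biased elements have density at most $\exp(O(h^e)-\kappa^2h^{e+1}/4)$. We choose $h$ so large that this is at most $\kappa$.

The quotient of $\Gamma$ by the image of $R$ is the Galois group of a number field $E_Z$ of bounded degree. It is unramified at the odd primes outside $\bigcup_iZ_i$. For an element of this Galois group let $\psi_Z$ be the proportion of its preimages in $\Gamma$ which are biased. This is a class function of mean at most $\kappa$. The probability that $y_p$ is biased is $\psi_Z(\operatorname{Frob}_p)$.

\emph{Step 5: the large prime.} We claim that for all $x'$ outside a set of density $\exp(-L^3)$ we have
\begin{equation}\label{cheb}
\sum_{p\in X_c}\psi(\operatorname{Frob}_p)\Big(\frac pd\Big)\ll\exp(-L^3)\,|X_c|
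\end{equation}
for every grid $Z$, both $\psi\in\{1,\psi_Z\}$, and every non-empty product $d$ of primes of $x'$.

Suppose first that $d$ involves a cell of primes greater than $\exp((\log B)^{3\eta})$. By \eqref{bilinear}, the average over that cell of the absolute value of the sum is $\ll\exp(-\frac17(\log B)^{3\eta})|X_c|$. There are only $\exp(O((\log B)^{2\eta}))$ choices of the grid and of the set of indices in $d$. So Markov's inequality gives the claim for these $d$.

For the other $d$ the Galois field $E_Z(\zeta_m,\sqrt d)$ has bounded degree, and the logarithm of its discriminant is $O(L(\log B)^{3\eta})$. The summand, with the condition modulo $m$ included, is a class function on its Galois group. It has mean zero, because the primes dividing $d$ are unramified in $E_Z(\zeta_m)$. By Lagarias and Odlyzko \cite{LO}, for a Galois field of degree $N$ and discriminant $\mathfrak d$ and for $\log y\geq10N(\log|\mathfrak d|)^2$, the Chebotarev theorem up to $y$ holds with error
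\[
O\big(y^\beta+y\exp(-c_1\sqrt{(\log y)/N})\big).
\]
Here $c_1>0$ is absolute and $\beta$ is a possible simple real zero of the Dedekind zeta function. By Stark \cite[Theorem 3]{Sta} this zero comes from a quadratic subfield. The conductor of that subfield is at most $\exp((\log B)^{4\eta})$, so (6) gives $\beta\le1-(\log B)^{-5\eta}$. As $\log y\gg(\log B)^{10\eta}$ for the endpoints of $X_c$, the claim follows. The same theorem gives $\sum_{p\in X_c}\psi_Z(\operatorname{Frob}_p)\ll\kappa|X_c|$.

Now use \eqref{cheb} to impose the prescribed symbols between $p$ and the $r-e-2$ primes of $x'$. There are $O(2^{-r}|X_c|)$ primes with these symbols. The expected number of them for which $y_p$ is biased is $O(\kappa2^{-r}|X_c|)$. For large $B$ these implied constants do not depend on $\kappa$. By \eqref{family} each grid therefore contributes $O(\kappa2^{-r}|X_c||Z|)$.

Finally we sum over the grids and over $x'$. By Lemma \ref{legendre}, the number of $(x',x)$ with the prescribed symbols, multiplied by $2^{1-r}|X_c|$, is $|\XX(\varepsilon)|+O(\exp(-L^3)|\XX|)$. So the sum in the lemma is $O(\kappa|\XX(\varepsilon)|+\exp(-L^3)|\XX|)$. Since $\kappa$ was arbitrary, this proves the lemma.
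\end{proof}

\subsection{Conics over the integers}

We now prove Theorem \ref{overZ}. For (i) we have $u=0$, so the integrand in Theorem \ref{main} is $\frac12\prod_p|2T_p|^{-1}$. The torsion subgroup of $K_p^\times/\Q_p^\times U_p$ has order $[\mathcal O_{K_p}^\times:U_p]$ times the ramification index.

Let $p$ be odd. Then $2T_p=0$ unless $v_p(D)$ is even and positive, which has probability $1/(p(p+1))$ in $\Omega_p$. In that case $T_p$ is the $2$-part of a cyclic group of order $p-1$ or $p+1$, each with probability $\frac12$. The mean of $|2T_p|^{-1}$ is then $\frac12+2^{1-v_2(p^2-1)}$. This gives the stated factor at $p$.

Let $p=2$ and put $e=v_2(D)$. The elements of $T_2[2]$ correspond to the primitive invertible ambiguous ideals of $\Z_2[\sqrt D]$. There is one of these if $D\equiv1\bmod4$, there are four if $8\mid D$, and there are two otherwise. For odd $e$ we have $|T_2|=2^{(e+1)/2}$. For even $e$ we have $|T_2|=2^{e/2}$ or $2^{e/2+1}$, according as $D/2^e$ is $1$ or $3$ modulo $4$. Solubility in $\Z_2$ is decided modulo $8$, and for $e\geq2$ it depends only on the odd coefficient. We obtain the following table, in which $j\geq0$.
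\[
\begin{array}{l|ccccc}
e&0&1&2&2j+3&2j+4\\\hline
\text{soluble proportion}&3/4&1/2&1/2&1/4&1/4\\
\text{mean of }|2T_2|^{-1}&1&1&3/4&2^{-j}&\frac34\,2^{-j}
\end{array}
\]
The pairs which are not both even have measure $\frac14$ for $e=0$ and $2^{-e-1}$ for each $e\geq1$. Hence $\mu_2(\Omega_2)=\frac{13}{32}$, and the integral of $|2T_2|^{-1}$ over $\Omega_2$ is $\frac{43}{112}$. This gives the constants
\[
\frac2\pi\cdot\frac{13}{16}=\frac{13}{8\pi},\qquad\frac12\cdot\frac{43}{112}\cdot\frac{32}{13}=\frac{43}{91}.
\]

For (ii) let $S$ be the set of primes dividing $n$. The conics which are locally soluble over $\Z$ are the conics of certain types which are locally soluble over $\Z_S$. So there are $O(B^2/\log B)$ of them. By \eqref{goal}, in each of these types the limiting proportion with a point over $\Z_S$ is at most $1-2^{-1-\omega(n)}$. On the other hand, (i) gives $\gg B^2/\log B$ pairs $(na,nb)$ of height at most $B$ for which there is a point over $\Z$. This proves (ii). \qed

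\end{document}
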